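\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem*{openproblem}{Open Problem}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\He}{{\mathbb H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\vint}[1]{\mathop{-\kern-10.5pt\int}\nolimits_{\kern-3pt #1}}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\rank}{rank}
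\DeclareMathOperator{\spt}{spt}

\begin{document}
\title{Quasisymmetric deformations, bounded variation\\
and rectifiability in metric spaces
\footnote{{\bf 2020 Mathematics Subject Classification}: 30L10, 30L15, 26B30, 53C17.
\hfill \break {\it Keywords\,}: metric measure space, total variation, Poincar\'e inequality,
metric doubling measure, rectifiability, Carnot group}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a complete Ahlfors $Q$-regular space with a $(1,Q)$-Poincar\'e inequality, we show that the
$(1,1)$-Poincar\'e inequality can hold in all of its metric doubling deformations only if the
space is $Q$-rectifiable. A purely unrectifiable space even has a deformation in which every
function has zero total variation. It follows that the David--Semmes theorem on strong
$A_\infty$ weights fails in every non-abelian Carnot group. We then determine exactly which
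Poincar\'e inequalities survive all deformations in a class of Carnot groups. In the first
Heisenberg group, none with exponent $p<4$ does.
\end{abstract}

\section{Introduction}

Following Miranda \cite{M}, the total variation of a function $u$ on a metric measure space
$(X,d,\mu)$ is the quantity
\begin{equation}\label{eq:tv}
\|Du\|(X):=\inf\left\{\liminf_{i\to\infty}\int_X g_{u_i}\,d\mu:\
u_i\in\Lip_{\loc}(X),\ u_i\to u\textrm{ in }L^1_{\loc}(X)\right\},
\end{equation}
where $g_{u_i}$ is the minimal $1$-weak upper gradient of $u_i$. The fine theory of $\BV$
functions, such as Lahti's theorem \cite{L} on lower semicontinuity in $1$-quasiopen sets, has been
developed for doubling measures supporting a $(1,1)$-Poincar\'e inequality. In this paper we ask
whether this theory is stable under the changes of metric that arise in quasiconformal geometry.

Suppose that $X$ is complete, Ahlfors $Q$-regular and supports a $(1,Q)$-Poincar\'e inequality. By a
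\emph{deformation} of $X$ we mean a quasisymmetrically equivalent metric that is again $Q$-regular.
These are the metrics given by the metric doubling measures, or strong $A_\infty$ weights, of
David and Semmes. Every deformation supports a $(1,Q)$-Poincar\'e inequality \cite{T,HK}, and so
a $(1,p)$-Poincar\'e inequality for some $p<Q$ depending on the deformation \cite{KZ}; see also
\cite{KM}. In $\R^n$ one can always take $p=1$, by David and Semmes \cite{DS}, and Semmes \cite{Se}
extended this to $n$-regular, linearly locally contractible $n$-manifolds.

Heinonen and Semmes \cite[Question 21]{HS} asked whether the same is true in the Heisenberg group;
see also the survey \cite{DPT}. This was recently answered in the negative by Huang and Bian
\cite{HB}. Using powers of the distance to a cylinder over the Koch snowflake, they found a
deformation of $\He^1$ in which the $(1,p)$-Poincar\'e inequality fails precisely for
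$p\le 3-\log 3/\log 2\approx 1.415$. Here $Q=4$, which leaves a wide gap.

We show that the underlying obstruction is unrectifiability. If every deformation of $X$ supports a
$(1,1)$-Poincar\'e inequality, then $Q$ is an integer and $X$ is $Q$-rectifiable. If $X$ is purely
unrectifiable, then it has a deformation in which \eqref{eq:tv} vanishes for every $u$ and every
measurable set is $1$-quasiopen. More precisely, if the Cheeger charts of $X$ have dimension at most
$m$ and $1\le p<Q/m$, then in some deformation the family of all nonconstant curves has zero
$p$-modulus. This is Theorem \ref{thm:main}. It yields a converse to Semmes's theorem,
Corollary \ref{cor:manifolds}.

In Carnot groups we can say more. For $\He^1$, the conclusion above holds for \emph{every} $p<4$, so
that no Poincar\'e inequality with $p<Q$ is stable. In contrast, every deformation of $\He^n$
supports a $(1,2+2/n)$-Poincar\'e inequality. In a product of $k$ groups, each of which is either $\R$
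or non-abelian with two generators, the stable exponents are exactly $p\ge Q/k$. This is
Theorem \ref{thm:carnot}. For $\He^n$ with $n\ge2$ our two bounds do not meet.

The deformations are given by infinite products of weights living on widely separated scales, as in
\cite{KL}. Each factor is small where a given function varies, but creates almost no shortcuts. We
obtain it by transplanting a Euclidean laminate \cite{MS} to $X$ through a Cheeger chart. The idea of
flattening distance functions by small perturbations is in the spirit of Bate \cite{Ba}. In $\He^1$ we
also use a map close to the horizontal projection that has horizontal rank at most one; maps with small
fibers close to this projection were constructed by Antonelli and Young \cite{AY}. Special spaces in which
the $p$-modulus vanishes, or in which the Poincar\'e exponent cannot be improved, were built earlier in
\cite{DiS,Sc}.

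\section{Notation and definitions}\label{sec:notation}

Here we fix our notation and standing assumptions, and record the known facts that we use.

Let $Q>1$. We always assume that $(X,d)$ is complete and that $\mu$ is a Borel regular measure with
$\mu(B(x,r))\approx r^Q$ for $0<r\le\diam X$. Here $a\approx b$ means that $a/C\le b\le Ca$ for a
constant $C$. Then $X$ is proper. For a Lipschitz map $f\colon X\to\R^m$ we let
\[
\Lip f(x):=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)},
\]
which is an upper gradient of $f$. For upper gradients, $p$-modulus and capacity we refer to \cite{HKST}.

The space supports a \emph{$(1,p)$-Poincar\'e inequality} if there are $C,\lambda\ge1$ such that
\[
\vint{B(x,r)}|u-u_{B(x,r)}|\,d\mu\le Cr\left(\vint{B(x,\lambda r)}g^p\,d\mu\right)^{1/p}
\]
for all balls, all $u\in L^1_{\loc}(X)$ and all upper gradients $g$ of $u$. It suffices to verify this
for Lipschitz $u$ and $g=\Lip u$ \cite[Theorem 8.4.2]{HKST}. We assume throughout that $X$ supports a
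$(1,Q)$-Poincar\'e inequality. Then $X$ is quasiconvex. Our results are invariant under bi-Lipschitz
changes of metric, and so we take $X$ to be geodesic. Thus a Lipschitz map with $\Lip f\le C$
everywhere is $C$-Lipschitz. Since $X$ is connected, every doubling measure $\nu$ on $X$ satisfies
\begin{equation}\label{eq:reverse}
\sum_{i=0}^{\infty}\nu(B(x,2^{-i}r))^{1/Q}\le C\nu(B(x,r))^{1/Q},\qquad 0<r\le\diam X.
\end{equation}

A \emph{deformation} of $X$ is a metric $d'$ such that the identity $(X,d)\to(X,d')$ is quasisymmetric
and $(X,d')$ carries a $Q$-regular measure $\nu$. We write $B'$ and $\Lip'$ for balls and pointwise
Lipschitz constants in $d'$. The measure $\nu$ is doubling on $(X,d)$, and
\begin{equation}\label{eq:mdm}
d'(x,y)\approx\nu(B(x,d(x,y)))^{1/Q}.
\end{equation}
Conversely, if $\nu$ is doubling and a metric $d'$ satisfies \eqref{eq:mdm}, then $d'$ is a deformation
with $Q$-regular measure $\nu$; see \cite{DS} or \cite[Chapter 14]{He}.

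We call a deformation \emph{$p$-trivial} if the family of all nonconstant rectifiable curves in
$(X,d',\nu)$ has zero $p$-modulus. Such a deformation supports no $(1,p)$-Poincar\'e inequality, and it
is $1$-trivial by H\"older's inequality. In a $1$-trivial deformation, zero is a $1$-weak upper gradient
of every function. Hence $\|Du\|(X)=0$ for all $u\in L^1_{\loc}$, and $\capa_1=\nu$. By the regularity
of $\nu$, every measurable set $U$ is then $1$-quasiopen, that is, $U\cup G$ is open for open sets $G$
of arbitrarily small $1$-capacity.

A function $f$ is \emph{differentiable} at $x$ with respect to a Lipschitz map $\varphi\colon X\to\R^m$ if
there is a unique $Df(x)\in\R^m$ with $\Lip(f-Df(x)\cdot\varphi)(x)=0$. By Cheeger \cite{Che}, almost all of
$X$ is covered by countably many \emph{Cheeger charts}. These are Borel sets of positive measure, each with
a map $\varphi$ with respect to which every Lipschitz function is differentiable a.e.\ in the set. The
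number $m$ is the dimension of the chart. We always have $m\le Q$ \cite[Corollary 8.5]{Da}, and a chart
of dimension $Q$ is $Q$-rectifiable \cite[Theorem 1.2]{BL}. Recall that a set is \emph{$Q$-rectifiable} if
almost all of it is covered by countably many Lipschitz images of subsets of $\R^Q$. We say that $X$ is
\emph{purely unrectifiable} if $Q\notin\N$ or if all such images have measure zero.

\section{Preliminary results}\label{sec:prelim}

In this section we prepare the local building block of our deformations. We begin with a quantitative
notion of chart.

Given $C_0\ge1$, a \emph{$C_0$-chart} is a compact set $K$ together with a $C_0$-Lipschitz map
$\varphi\colon X\to\R^m$ with the following two properties. Every Lipschitz function is differentiable a.e.\ in
$K$ with respect to $\varphi$, and at a.e.\ $x\in K$ we have $|a|\le\Lip(a\cdot\varphi)(x)$ for all $a\in\R^m$. Then
$|Df|\le\Lip f$ a.e.\ in $K$. For vector-valued $F$ we define the matrix $DF$ row by row, and
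$|DF|$ is its operator norm.

\begin{definition}\label{def:rank}
A Borel set $U\subset X$ has \emph{rank at most $k$} if, for some $C_0$, almost all of $U$ is covered by
countably many $C_0$-charts $(K,\varphi)$ with the following property. For every $\eps>0$ there is a
$C_0$-Lipschitz map $F\colon X\to\R^m$ with $|F-\varphi|<\eps$ in $X$ and $\rank DF\le k$ a.e.\ in $K$.
\end{definition}

\begin{lemma}\label{lem:charts}
A countable union of Cheeger charts of dimension at most $k$ has rank at most $k$.
\end{lemma}

\begin{proof}
Consider one chart, with $\varphi\colon X\to\R^m$. At a.e.\ point $x$ of it, $a\mapsto\Lip(a\cdot\varphi)(x)$ is a
norm. By John's theorem there is a rational matrix $R$ with
$|a|\le\Lip(a\cdot R\varphi)(x)\le2\sqrt m|a|$ for all $a$, and then $\Lip(R\varphi)(x)\le 2m$. Thus up to a null set,
the chart splits into countably many compact sets $K$ on which $R$ is constant and $R\varphi$ is
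$3m$-Lipschitz. Extend $R\varphi|_K$ to a $3m^{3/2}$-Lipschitz map $\widetilde\varphi$ on $X$. Since $\mu$ is doubling,
$\Lip(\widetilde\varphi-R\varphi)=0$ at the density points of $K$. Hence $(K,\widetilde\varphi)$ is a $3k^{3/2}$-chart, and we can
take $F=\widetilde\varphi$.
\end{proof}

The next lemma gives a function of Euclidean space that varies essentially only where a map close to the
identity is strongly contracting.

\begin{lemma}\label{lem:laminate}
Let $k\in\N$, $\Lambda\ge1$ and $0<\delta\le1/\Lambda$. There are $C(k,\Lambda)$-Lipschitz maps $\Xi\colon\R^k\to\R$ and
$\Psi\colon\R^k\to\R^k$ such that $\Xi_0(y):=\Xi(y)-y_1$ and $\Psi_0(y):=\Psi(y)-y$ are $\Z^k$-periodic, and a
periodic Borel set $S$ with $|S\cap[0,1]^k|\le1/2$, such that
\begin{align*}
|\nabla\Xi|\le3(4\Lambda)^{k-1}\ \textrm{ and }\ |D\Psi|\le2k/\Lambda\quad&\textrm{a.e.\ in }S,\\
|\nabla\Xi|\le\delta\quad&\textrm{a.e.\ in }\R^k\setminus S.
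\end{align*}
\end{lemma}

\begin{proof}
A laminate of finite order is a probability measure on matrices that is obtained from a Dirac mass
$\delta_Z$ by finitely many splittings. Each splitting replaces an atom by two atoms that have the same total mass
and barycenter, and that differ by a matrix of rank one. By \cite[Lemma 3.2]{MS}, for small $\delta$ there is
a Lipschitz map on $[0,1]^k$ with boundary values $y\mapsto Zy$, whose derivative is within $\delta$ of each atom on
a set of measure equal to the mass of that atom.

Write matrices by rows as $(\xi;b_1,\dots,b_k)$ and start from $Z=(e_1;e_1,\dots,e_k)$. We use two kinds of
splittings into equal halves:
\begin{enumerate}[(I)]
\item the rows $(\xi;b_j)$ become $(2\xi;b_j-s\xi)$ and $(0;b_j+s\xi)$, where $s\in\R$;
\item the row $\xi$ becomes $\xi+\zeta$ and $\xi-\zeta$, where $\zeta\in\R^k$.
\end{enumerate}
Atoms with $\xi=0$ are not split further. First apply (I) with $j=1$ and $s=1$, which gives the atom
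$(2e_1;0,e_2,\dots,e_k)$. Then for $j=2,\dots,k$ in turn, treat each atom with $\xi\neq0$ as follows. Apply (II)
with $\zeta=\Lambda|\xi|e_j$, and then apply (I) to the two halves with $s=\pm(\Lambda|\xi|)^{-1}$. In the resulting atoms with
nonzero first row, the row $b_j=e_j$ has become
\[
e_j\mp\frac{\xi\pm\Lambda|\xi|e_j}{\Lambda|\xi|}=\mp\frac{\xi}{\Lambda|\xi|},
\]
and $|\xi|$ has grown by a factor of at most $4\Lambda$. In the end the atoms with $\xi\ne0$ have total mass $2^{-k}$,
and they satisfy $|\xi|\le2(4\Lambda)^{k-1}$ and $|b_j|\le1/\Lambda$ for all $j$. Let $(\Xi,\Psi)$ be the map given by
\cite{MS}, extended so that $\Xi_0$ and $\Psi_0$ are periodic. Let $S$ be the set where its derivative is close to
one of these atoms.
\end{proof}

Now we transplant this to $X$. The restriction $p<Q/k$ enters only here.

\begin{lemma}\label{lem:cell}
Let $U$ have rank at most $k$ and let $1\le p<Q/k$. There are $C_1,M\ge1$ and $0<\eta<1/2$ with
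\begin{equation}\label{eq:gain}
M^p(2\eta)^{Q-p}\le1
\end{equation}
such that the following holds. Let $(K,\varphi)$ be one of the charts in Definition \ref{def:rank}, let
$K'\subset K$ be compact, $|a|=1$ and $\eps>0$. Then there are $C_1$-Lipschitz maps $v\colon X\to\R$ and
$\Phi\colon X\to\R^m$, and a compact set $A'\subset K'$, such that $|v-a\cdot\varphi|<\eps$ and $|\Phi-\varphi|<\eps$ in $X$, and
\[
\mu(A')\le\frac{\mu(K')}{2},\qquad \Lip v\le M\ \textrm{ and }\ \Lip\Phi\le\eta\ \textrm{ in }A',\qquad
\int_{K'\setminus A'}\Lip v\,d\mu\le\eps.
\]
\end{lemma}

\begin{proof}
Let $M:=4C_0^2(4\Lambda)^{k-1}$ and $\eta:=3kC_0^2/\Lambda$. Then $M^p(2\eta)^{Q-p}$ is a constant multiple of
$\Lambda^{kp-Q}$, so we can fix $\Lambda$ such that $\eta<1/2$ and \eqref{eq:gain} holds. Let $\delta\le1/\Lambda$ be small, and take
$\Xi,\Psi,S$ from Lemma \ref{lem:laminate}. Take $F$ as in Definition \ref{def:rank} with $|F-\varphi|<\eps/2$.

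Choose finitely many disjoint compact sets $K_\alpha\subset K'$, with $\mu(K'\setminus\bigcup K_\alpha)<\delta$, such that $F$ is
differentiable and $|DF-L_\alpha|<\delta$ in $K_\alpha$. Here $L_\alpha$ is a matrix with $\rank L_\alpha\le k$ and $|L_\alpha|\le C_0$. Thus
$\Lip(F-L_\alpha\varphi)\le C_0\delta$ in $K_\alpha$. Write $L_\alpha=B_\alpha P_\alpha$, where $P_\alpha\colon\R^m\to\R^k$, $|P_\alpha|\le1$ and
$|B_\alpha|\le C_0$. After an orthogonal transformation of $\R^k$, we have $B_\alpha^Ta=b_\alpha e_1$ with $0\le b_\alpha\le C_0$.

Take Lipschitz functions $0\le\chi_\alpha\le1$ with disjoint compact supports such that $\chi_\alpha=1$ near $K_\alpha$. For
$\lambda>0$ and $\tau_\alpha\in[0,1]^k$, let $y_\alpha:=\lambda P_\alpha\varphi+\tau_\alpha$ and
\[
v:=a\cdot F+\frac1\lambda\sum_\alpha\chi_\alpha b_\alpha\Xi_0(y_\alpha),\qquad
\Phi:=F+\frac1\lambda\sum_\alpha\chi_\alpha B_\alpha\Psi_0(y_\alpha).
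\]
Fix $\lambda$ so large that, for all choices of $\tau_\alpha$, the added terms are smaller than $\eps/2$ and both maps are
Lipschitz with constant $C_1:=C_0+C_0^2(C(k,\Lambda)+1)+1$. Near $K_\alpha$ we have, up to additive constants,
\[
v=a\cdot(F-L_\alpha\varphi)+\lambda^{-1}b_\alpha\Xi(y_\alpha),\qquad
\Phi=(F-L_\alpha\varphi)+\lambda^{-1}B_\alpha\Psi(y_\alpha).
\]
If $x\in K_\alpha$ and $\Xi,\Psi$ are differentiable at $y_\alpha(x)$, it follows that
\[
\Lip v(x)\le C_0\delta+C_0^2|\nabla\Xi(y_\alpha(x))|,\qquad
\Lip\Phi(x)\le C_0\delta+C_0^2|D\Psi(y_\alpha(x))|.
\]
By Fubini's theorem we can choose $\tau_\alpha$ such that $\mu(K_\alpha\cap y_\alpha^{-1}(S))\le\mu(K_\alpha)/2$, and such that for
a.e.\ $x\in K_\alpha$ the maps $\Xi,\Psi$ are differentiable at $y_\alpha(x)$ and satisfy the bounds of Lemma
\ref{lem:laminate} there. Let $A'$ be a compact set of such points $x$ with $y_\alpha(x)\in S$, omitting a set of
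measure less than $\delta$. Then the bounds in $A'$ hold, and
$\int_{K'\setminus A'}\Lip v\,d\mu\le2C_0^2\delta\mu(K')+2C_1\delta$. This is at most $\eps$ if $\delta$ is small.
\end{proof}

Finally, we need to compare Lipschitz functions in the two metrics. We use discrete convolutions.

\begin{lemma}\label{lem:convolution}
Let $d'$ be a deformation with $d\nu=w^Q\,d\mu$, let $1\le p<Q$, and let $g$ be a $d$-Lipschitz function with
compact support. Then $g$ is the uniform limit as $t\to0$ of $d'$-Lipschitz functions $g_t$ with
\[
\limsup_{t\to0}\int_X(\Lip'g_t)^p\,d\nu\le C\int_X(\Lip g)^pw^{Q-p}\,d\mu,
\]
where $C$ does not depend on $g$.
\end{lemma}

\begin{proof}
Let $\{x_i\}$ be a maximal $t$-separated set in $d'$, and let $\{\psi_i\}$ be a partition of unity with $\psi_i$
supported in $B'(x_i,2t)$ and $C/t$-Lipschitz in $d'$. Let $g_t:=\sum g(x_i)\psi_i$ and
$s=s_t(x):=\sup\{d(x,y):y\in B'(x,4t)\}$. By quasisymmetry, $\nu(B(x,s))\approx t^Q$ and $\mu(B'(x,4t))\approx s^Q$.
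Moreover,
\[
\Lip'g_t(x)\le\frac Ct\sup_{d(x,y)\le s}|g(y)-g(x)|.
\]
At Lebesgue points of $w^Q$ with $w(x)>0$, and thus $\nu$-a.e., this gives
$\limsup_{t\to0}\Lip'g_t\le C\Lip g/w$. It also gives $(\Lip'g_t(x))^Q\le C(g)t^{-Q}\mu(B'(x,4t))$. The functions
$g_t$ are supported in a fixed bounded set, and so by Fubini's theorem $\Lip'g_t$ is bounded in $L^Q(\nu)$. Thus
$(\Lip'g_t)^p$ is uniformly integrable, and the claim follows from Fatou's lemma.
\end{proof}

\section{Main results}\label{sec:main}

We now turn to the construction of the deformations and its consequences for general spaces.

\begin{theorem}\label{thm:main}
\hfill
\begin{enumerate}[(1)]
\item If every deformation of $X$ supports a $(1,1)$-Poincar\'e inequality, then $Q\in\N$ and $X$ is
$Q$-rectifiable.
\item If $X$ is purely unrectifiable, then it has a $1$-trivial deformation.
\item If all Cheeger charts of $X$ have dimension at most $m$ and $1\le p<Q/m$, then $X$ has a $p$-trivial
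deformation.
\end{enumerate}
\end{theorem}

We will derive this from the following statement, which is also needed in Section \ref{sec:carnot}.

\begin{theorem}\label{thm:rank}
Let $U\subset X$ have rank at most $k$ and let $1\le p<Q/k$. If $\mu(U)>0$, then $X$ has a deformation that does
not support a $(1,p)$-Poincar\'e inequality. If $\mu(X\setminus U)=0$, then $X$ has a $p$-trivial deformation.
\end{theorem}

Fix $U$, $k$ and $p$ as in this theorem, and take the constants of Lemma \ref{lem:cell}. Let
\[
L:=\max\{2+2(C_0+C_1),\,1/(2\eta)\}.
\]
By a \emph{weight} we mean a continuous function $w\colon X\to(0,\infty)$ that equals $1$ outside a compact set. We
define
\[
d_w(x,y):=\inf_\gamma\int_\gamma w\,ds,\qquad E(u,w,A):=\int_A(\Lip u)^pw^{Q-p}\,d\mu,
\]
where the infimum is over the curves joining $x$ and $y$. First we carry out a single step of the
construction.

\begin{proposition}\label{prop:step}
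Let $w$ be a weight, let $u$ be Lipschitz with compact support, and let $A\subset U$ be a bounded Borel set. Let
$T:=\{x:\dist(x,A)\le1\}$. Then there are weights $w_i$ with $w/L\le w_i\le Lw$, uniformly Lipschitz functions
$u_i$, and compact sets $A_i\subset A$, such that $w_i=w$ and $u_i=u$ outside $T$, and as $i\to\infty$,
\begin{enumerate}[(a)]
\item $u_i\to u$ uniformly, and $d_{w_i}\ge d_w-o(1)$ uniformly in $X\times X$;
\item $\chi_{A_i}$ converges weakly* in $L^\infty(X)$ to a function $h\le\chi_A/2$;
\item $w_i-(2\eta\chi_{A_i}+L\chi_{A\setminus A_i}+\chi_{X\setminus A})w\to0$ in measure;
\item $\big(\Lip u_i-(M\chi_{A_i}+\chi_{X\setminus A})\Lip u\big)_+\to0$ in measure.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $0<\eps<1$ with $2C_0\eps\le\eta\inf w$. Choose $x_1,\dots,x_N\in T$ such that every point of $T$ is within
$d_w$-distance $\eps$ of one of them. Let $f_0:=u$ and $f_n:=d_w(x_n,\cdot)$, so that $\Lip f_n\le w$ for $n\ge1$.

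Choose finitely many disjoint compact sets $K_\alpha\subset A$ of diameter less than $\eps$, with
$\mu(A\setminus\bigcup K_\alpha)<\eps$, each contained in one of the charts of Definition \ref{def:rank}. Denote the chart map
by $\varphi_\alpha$. We can arrange that in $K_\alpha$ all $f_n$ are differentiable with $|Df_n|\le\Lip f_n$, and that
$|Df_n-\ell_{n,\alpha}|<\eps$, where $\ell_{n,\alpha}:=Df_n(z_\alpha)$ for a point $z_\alpha\in K_\alpha$. Thus
\begin{equation}\label{eq:linear}
\Lip(f_n-\ell_{n,\alpha}\cdot\varphi_\alpha)\le C_0\eps\quad\textrm{in }K_\alpha.
\end{equation}
By taking the $K_\alpha$ small, we also find disjoint open sets $O_\alpha$ with $K_\alpha\subset O_\alpha\subset T$ and
$w(z_\alpha)\le\frac32w$ in $O_\alpha$, such that $O:=\bigcup O_\alpha$ satisfies $\mu(O\setminus\bigcup K_\alpha)<\eps$. Take Lipschitz
functions $0\le\chi_\alpha\le1$ that have compact support in $O_\alpha$ and equal $1$ near $K_\alpha$.

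Write $\ell_{0,\alpha}=|\ell_{0,\alpha}|a_\alpha$ with $|a_\alpha|=1$. Apply Lemma \ref{lem:cell} to $K_\alpha$ and $a_\alpha$ with an error
$\eps'$, to obtain $v_\alpha$, $\Phi_\alpha$ and $A'_\alpha$. Let $A':=\bigcup A'_\alpha$ and
\[
\widetilde u:=u+\sum_\alpha\chi_\alpha|\ell_{0,\alpha}|(v_\alpha-a_\alpha\cdot\varphi_\alpha),\qquad
\widetilde f_n:=f_n+\sum_\alpha\chi_\alpha\ell_{n,\alpha}\cdot(\Phi_\alpha-\varphi_\alpha),\quad n\ge1.
\]
Choose $\eps'$ so small that the added terms, and their products with $\Lip\chi_\alpha$ in place of $\chi_\alpha$, are smaller
than $\eps$, and so that $\sum_\alpha\int_{K_\alpha\setminus A'_\alpha}\Lip v_\alpha\,d\mu<\eps$.

The Lipschitz constant of $\widetilde u$ is bounded independently of $\eps$, and $\Lip\widetilde u=\Lip u$ outside $O$. In
$K_\alpha$, \eqref{eq:linear} gives
\begin{equation}\label{eq:new u}
\Lip\widetilde u\le C_0\eps+(\Lip u+\eps)\Lip v_\alpha.
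\end{equation}
For $n\ge1$, we have $\Lip\widetilde f_n\le w+\frac32(C_0+C_1)w+\eps\le Lw$ in $O$. By \eqref{eq:linear}, we have
$\Lip\widetilde f_n\le C_0\eps+\frac32\eta w\le2\eta w$ in $A'$. So if we define
\[
\rho:=2\eta\chi_{A'}+L\chi_{O\setminus A'}+\chi_{X\setminus O},
\]
then $\Lip\widetilde f_n\le\rho w$ everywhere. Given $x,y\in T$, pick $n$ with $d_w(x_n,x)\le\eps$. Every curve $\gamma$ from
$x$ to $y$ satisfies
\begin{equation}\label{eq:no shortcut}
\int_\gamma\rho w\,ds\ge\widetilde f_n(y)-\widetilde f_n(x)\ge d_w(x,y)-4\eps.
\end{equation}

Since $A'$ is compact and $O$ is open, $\rho$ is lower semicontinuous. The continuous functions
$\rho_j(x):=\inf_y(\rho(y)+jd(x,y))$ increase to $\rho$, take values in $[2\eta,L]$, and equal $1$ outside $O$ for
large $j$. Almost minimizing curves for $d_{\rho_jw}$ between points of $T$ have uniformly bounded length. So
by the Arzel\`a--Ascoli theorem and the lower semicontinuity of $\gamma\mapsto\int_\gamma\rho_jw\,ds$, we get
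$d_{\rho_jw}\to d_{\rho w}$ in $T\times T$. By Dini's theorem the convergence is uniform. Fix a large $j$ such that
$\|\rho_j-\rho\|_{L^1(X)}<\eps$ and such that, by \eqref{eq:no shortcut}, the weight $\widetilde w:=\rho_jw$ satisfies
$d_{\widetilde w}\ge d_w-5\eps$ in $T\times T$. The same then holds in $X\times X$, as we see by considering the first and
last points of a curve in $T$.

Let $(w_i,u_i,A_i)$ be the triples $(\widetilde w,\widetilde u,A')$ for a sequence $\eps\to0$. Then (a) and (c) are clear, and
(d) follows from \eqref{eq:new u}. Since $\mu(A'_\alpha)\le\mu(K_\alpha)/2$ and $\diam K_\alpha<\eps$, we have
$\limsup_i\int_{A_i}\psi\,d\mu\le\frac12\int_A\psi\,d\mu$ for all continuous $\psi\ge0$. Thus (b) holds for a subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
\emph{Step 1: Consequences of Proposition \ref{prop:step}.} By (b)--(d) and \eqref{eq:gain},
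\begin{align}
\limsup_i\int_{A_i}w_i^Q\,d\mu&\le\frac12\int_Aw^Q\,d\mu,\label{eq:c1}\\
\limsup_i\|w_i^Q-w^Q\|_{L^1(X)}&\le L^Q\int_Aw^Q\,d\mu,\label{eq:c2}\\
\limsup_iE(u_i,w_i,A_i)&\le\frac12E(u,w,A),\label{eq:c3}\\
\limsup_iE(u_i,w_i,X\setminus A_i)&\le E(u,w,X\setminus A).\label{eq:c4}
\end{align}
Note that \eqref{eq:c1} and \eqref{eq:c4} also hold with $w$ in place of $w_i$. Replacing $(u,A)$ by
$(u_i,A_i)$ while keeping $w$ will be called \emph{thinning}.

Let $\kappa:=2L^Q$. In $A$ we have $(1-h)L^Q\ge1$ and $L^Q+\kappa h\le\kappa$. So (b) and (c) give, for compactly
supported Lipschitz functions $0\le\psi\le1$,
\begin{equation}\label{eq:c5}
\begin{split}
\int_X\psi w_i^Q\,d\mu&\ge\int_X\psi w^Q\,d\mu-o(1),\\
\int_X\psi w_i^Q(1+\kappa\chi_{A_i})\,d\mu&\le\int_X\psi w^Q(1+\kappa\chi_A)\,d\mu+o(1).
\end{split}
\end{equation}
The errors are uniform among all $\psi$ with a given Lipschitz constant, since these form a precompact subset of
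$C(T)$.

\emph{Step 2: Iteration.} Let $\psi_{x,s}(y):=\min\{1,(2-d(x,y)/s)_+\}$. Let $\mathcal F$ be the family of these functions
with $x$ in a countable dense set and $s$ rational. Let $(f_n)$ be a sequence in which every member of
$\mathcal F$ occurs infinitely often.

We construct weights $w_0:=1,w_1,w_2,\ldots$ and sets $A_1,A_2,\ldots$, each obtained by an application of
Proposition \ref{prop:step} to the previous weight. In particular $w_j\ge L^{-j}$. Let $r_0:=\infty$ and
$\eps_0:=1$. Once $w_j$ is defined, choose $0<r_j\le\min\{r_{j-1}/2,1,\diam X\}$ so small that $w_j$ varies by a
factor of at most $2$ in every ball of radius $4r_j$, and let
\[
\eps_j:=2^{-j-2}\min\Big\{L^{-j}r_j,\ L^{-jQ}\inf_{x\in X}\mu(B(x,r_j/2))\Big\}.
\]
For $j\ge1$ we will make sure that, for all $\psi=\psi_{x,s}$ with $s\ge r_j/2$,
\begin{equation}\label{eq:invariant}
\begin{split}
d_{w_{j+1}}&\ge d_{w_j}-\eps_j,\\
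\int_X\psi w_{j+1}^Q\,d\mu&\ge\int_X\psi w_j^Q\,d\mu-\eps_j,\\
\int_X\psi w_{j+1}^Q(1+\kappa\chi_{A_{j+1}})\,d\mu&\le\int_X\psi w_j^Q(1+\kappa\chi_{A_j})\,d\mu+\eps_j.
\end{split}
\end{equation}

The construction proceeds in rounds. Suppose that round $n$ begins with the weight $w_j$, $j=j(n)$. Choose
$0<\sigma_n<\min\{2^{-n},\eps_j/(2\kappa)\}$, subject to one more smallness condition given below. Start with $u:=f_n$
and $A:=U\cap\spt f_n$, and perform thinning until $\int_Aw_j^Q\,d\mu<\sigma_n$. Let $E_0>E(u,w_j,A)$. Then apply
Proposition \ref{prop:step} repeatedly, each time replacing the current triple $(w,u,A)$ by a term of the resulting
sequence. The new weights and sets are $w_{j+1},A_{j+1}$, $w_{j+2},A_{j+2}$, and so on. By (a) and
\eqref{eq:c1}--\eqref{eq:c5}, if we always choose a late enough term, then the following hold.
\begin{itemize}
\item After $s$ applications, $\int_Aw^Q\,d\mu<2^{-s}\sigma_n$ and $E(u,w,A)<2^{-s}E_0$. The next application changes
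$w^Q$ by less than $2^{-s}L^Q\sigma_n$ in $L^1(X)$.
\item Throughout the round, including the thinning, $\sup|u-f_n|<1/n$ and
\[
E(u,w,X\setminus A)<E(f_n,w_{j(n)},X\setminus U)+1/n.
\]
\item The inequalities \eqref{eq:invariant} hold. In the first application of the round, the thinned set is
used instead of $A_j$, and the last inequality holds because $\kappa\sigma_n<\eps_j/2$.
\end{itemize}
We end the round, after at least one application, as soon as $E(u,w,A)<1/n$. Denote the final function
by $g_n$.

Round $n$ changes $w^Q$ by at most $2L^Q\sigma_n$ in $L^1(X)$. Hence there is a function $w\ge0$ with
$\|w_j^Q-w^Q\|_{L^1(X)}\to0$. By H\"older's inequality, for any Borel set $Y$,
\[
|E(g,w,Y)-E(g,w_j,Y)|\le\|\Lip g\|_{L^Q(X)}^p\|w^Q-w_j^Q\|_{L^1(X)}^{1-p/Q}.
\]
Thus we can require each $\sigma_n$ to be so small, depending on $g_1,\dots,g_{n-1}$, that
$E(g_n,w,X)\le E(f_n,w_{j(n)},X\setminus U)+3/n$ for all $n$. So for every $f\in\mathcal F$, along the indices with $f_n=f$,
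\begin{equation}\label{eq:energy}
g_n\to f\ \textrm{ uniformly}\qquad\textrm{and}\qquad\limsup_nE(g_n,w,X)\le E(f,w,X\setminus U).
\end{equation}

\emph{Step 3: The limit is a deformation.} Let $d\nu_l:=w_l^Q\,d\mu$. We claim that for all $l$, $x$ and $r>0$ there is
a number $b>0$ such that
\begin{equation}\label{eq:uniform}
\nu_l(B(x,r))\approx\nu_l(B(x,2r))\approx b^Q\mu(B(x,r)),\qquad d_{w_l}(x,y)\ge br/C\ \textrm{ if }d(x,y)=r,
\end{equation}
with constants independent of $l$, $x$ and $r$. Let $j\ge1$ be the smallest index with $r_j\le r$. If $l<j$, then
$r<r_l$, and we can take $b=w_l(x)$. Suppose that $l\ge j$, and let $b:=w_{j-1}(x)$. Since $r<r_{j-1}$, we have
$b/(2L)\le w_j\le2Lb$ in $B(x,4r)$, so \eqref{eq:uniform} holds for $w_j$. Let $\psi=\psi_{x,s}$ with $r/2\le s\le2r$, and
let $d(x,y)=r$. By the choice of the $\eps_i$, the sum $\sum_{i\ge j}\eps_i$ is at most half of $\int\psi\,d\nu_j$ and at most
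half of $d_{w_j}(x,y)$. Summing \eqref{eq:invariant}, we obtain
\[
\frac12\int_X\psi\,d\nu_j\le\int_X\psi\,d\nu_l\le(\kappa+2)\int_X\psi\,d\nu_j,\qquad d_{w_l}(x,y)\ge\frac12d_{w_j}(x,y).
\]
This proves \eqref{eq:uniform}.

Thus the measures $\nu_l$ are uniformly doubling, and $d_{w_l}(x,y)\ge\nu_l(B(x,r))^{1/Q}/C$ for $r=d(x,y)$. For the
opposite inequality, note that $w_l$ is an upper gradient of $d_{w_l}(x,\cdot)$. The $(1,Q)$-Poincar\'e inequality,
the usual telescoping argument and \eqref{eq:reverse} give
\[
d_{w_l}(x,y)\le C\sum_{i=0}^\infty\Big(\nu_l(B(x,2^{-i}r))^{1/Q}+\nu_l(B(y,2^{-i}r))^{1/Q}\Big)\le C\nu_l(B(x,r))^{1/Q}.
\]
It follows that $d\nu:=w^Q\,d\mu$ is doubling, and that $d':=\limsup_ld_{w_l}$ is a metric satisfying \eqref{eq:mdm}.
So $d'$ is a deformation.

\emph{Step 4: Conclusion.} By \eqref{eq:energy} and Lemma \ref{lem:convolution}, every $f\in\mathcal F$ is a uniform limit of
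$d'$-Lipschitz functions $h_n$ with
\begin{equation}\label{eq:final energy}
\limsup_n\int_X(\Lip'h_n)^p\,d\nu\le CE(f,w,X\setminus U).
\end{equation}
Suppose that $\mu(X\setminus U)=0$. By Fuglede's lemma, along a subsequence we have $\int_\gamma\Lip'h_n\,ds\to0$ for $p$-a.e.\
curve $\gamma$ in $(X,d',\nu)$. Hence $f$ is constant on $p$-a.e.\ curve. Since $\mathcal F$ is countable and separates
points, $d'$ is $p$-trivial.

Now suppose only that $\mu(U)>0$, and assume that $d'$ supports a $(1,p)$-Poincar\'e inequality. Let $x_0$ be a density
point of $U$, and let $f=\psi_{x,r}\in\mathcal F$ with $r$ small and $d(x,x_0)<r$. Let $R:=\nu(B(x,r))^{1/Q}$, and let $B'$ be a
$d'$-ball of radius $CR$ containing $B(x,4r)$. We have $f=1$ in $B(x,r)$, and $f=0$ in another ball of radius $r$
contained in $B(x,4r)$. So the mean oscillation of $f$ in $B'$ with respect to $\nu$ is at least some $c>0$ that is
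independent of $r$. By H\"older's inequality,
\[
E(f,w,X\setminus U)\le Cr^{-p}\mu(B(x,3r)\setminus U)^{p/Q}R^{Q-p}.
\]
Applying the Poincar\'e inequality to $h_n$ in $B'$ and using \eqref{eq:final energy}, we get
\[
c\le CR\big(R^{-Q}E(f,w,X\setminus U)\big)^{1/p}\le C\left(\frac{\mu(B(x_0,4r)\setminus U)}{r^Q}\right)^{1/Q}.
\]
Letting $r\to0$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (3) follows from Lemma \ref{lem:charts} and Theorem \ref{thm:rank}. Let $k$ be the largest integer smaller than
$Q$, and let $U$ be the union of the charts of dimension at most $k$ in a countable cover of $X$ by Cheeger charts.
Then $U$ has rank at most $k$, and $1<Q/k$. As recalled in Section \ref{sec:notation}, either $\mu(X\setminus U)=0$, or
$Q\in\N$ and $X\setminus U$ is $Q$-rectifiable. In case (1), Theorem \ref{thm:rank} with $p=1$ gives $\mu(U)=0$. In case (2)
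we have $\mu(X\setminus U)=0$, and Theorem \ref{thm:rank} applies again.
\end{proof}

When $m=1$, part (3) covers all $p<Q$, which is the best possible range. For manifolds, Theorem
\ref{thm:main} leads to a characterization. Recall that $X$ is \emph{linearly locally contractible} if there is $C$
such that every ball $B(x,r)$ with $r<\diam X/C$ is contractible inside $B(x,Cr)$.

\begin{corollary}\label{cor:manifolds}
Let $X$ be a linearly locally contractible, orientable topological $n$-manifold. If $Q=n$, then every deformation of $X$
supports a $(1,1)$-Poincar\'e inequality. Otherwise $X$ has a $1$-trivial deformation.
\end{corollary}

\begin{proof}
Linear local contractibility is a quasisymmetric invariant, and so the case $Q=n$ is Semmes's theorem
\cite[Theorem B.10]{Se}. Otherwise $Q>n$, and it suffices to show that $X$ is purely unrectifiable. If it is not,
then by \cite{Ki} there is a bi-Lipschitz map $\iota\colon Y\to X$, where $Y\subset\R^Q$ has $0$ as a density point. Extend
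$\iota^{-1}$ to a Lipschitz map $H\colon X\to\R^Q$. Given $\delta>0$ and a small enough $r$, triangulate $[-r,r]^Q$ with mesh
$\delta r$, and send each vertex to $\iota(y)$ for some $y\in Y$ within distance $\delta r$ of it. By linear local
contractibility this extends, skeleton by skeleton, to a continuous map $G\colon[-r,r]^Q\to X$ with
$|H\circ G-\mathrm{id}|\le C\delta r$. Since $\dim X<Q$, the map $H$ is a uniform limit of continuous maps that omit the
value $0$ \cite[Theorem VI.1]{HW}. For small $\delta$ this contradicts Brouwer's theorem.
\end{proof}

\section{Carnot groups}\label{sec:carnot}

In this section we apply Theorem \ref{thm:rank} in Carnot groups, where the rank can be smaller than the dimension of
the charts, and we prove a matching positive result.

Let $G$ be a Carnot group with first layer $V_1\cong\R^m$, Carnot--Carath\'eodory metric $d$, dilations $\delta_\lambda$ and
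homogeneous dimension $Q>1$. We call $m$ the number of generators. The Haar measure $\mu$ is invariant under both left
and right translations, and we normalize it so that $\mu(B(x,r))=r^Q$. The group supports a $(1,1)$-Poincar\'e
inequality \cite{J}. Let $\pi\colon G\to\R^m$ be the projection to the first layer, and let $d_Hf$ be the horizontal
differential of $f$. By Pansu's theorem \cite{P}, $(K,\pi)$ is a $1$-chart for every compact set $K$, with $Df=d_Hf$.

\begin{theorem}\label{thm:carnot}
\hfill
\begin{enumerate}[(1)]
\item If $G$ is non-abelian with $m$ generators, then it has a $p$-trivial deformation for every $1\le p<Q/(m-1)$.
\item If $V_1$ is spanned by $k$-dimensional abelian subspaces, then every deformation of $G$ supports a
$(1,Q/k)$-Poincar\'e inequality.
\item Let $G=G_1\times\dots\times G_k$, where each factor is either $\R$ or non-abelian with two generators. If $p\ge Q/k$,
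then every deformation of $G$ supports a $(1,p)$-Poincar\'e inequality. If $1\le p<Q/k$, then $G$ has a $p$-trivial
deformation.
\end{enumerate}
\end{theorem}

The reduction of the rank comes from a family of horizontal helices.

\begin{lemma}\label{lem:helix}
There are smooth functions $P(s,\tau)$ and $H(s,\tau)$ on $\R^2$, periodic in $\tau$, such that $P=0$ for $s\le-2$, $P=1$ for
$s\ge2$, $H=0$ for $|s|\ge2$, and
\begin{equation}\label{eq:helix}
P_s(1+sH_\tau)-sP_\tau H_s=0.
\end{equation}
\end{lemma}

\begin{proof}
Consider the map $(c,\theta)\mapsto(s,\tau)$ given by
\[
s=c+\cos\theta,\qquad\tau=-c\sin\theta-\frac\theta2-\frac{\sin2\theta}4.
\]
We have $\tau_\theta=-s\cos\theta$, and the Jacobian is $-(1+c\cos\theta)$. The curve $c=0$ descends to an embedded,
noncontractible circle in the cylinder $\R\times(\R/\pi\Z)$, since $\tau$ is strictly decreasing along it. So for small
$c_0>0$, the map is a diffeomorphism from $[-c_0,c_0]\times(\R/2\pi\Z)$ onto an annulus in $\{|s|<2\}$ that separates the two
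ends of the cylinder. Outside the annulus, let $H=0$, let $P=0$ on the left, and let $P=1$ on the right. In the annulus,
let $P=\beta(c)$ and $H=\gamma(c)\sin\theta$. Here $\beta$ is smooth and equals the adjacent constant for $|c|\ge c_0/2$, and
$\gamma\in C_c^\infty((-c_0,c_0))$ equals $1$ for $|c|\le c_0/2$. Wherever $dP\ne0$, both $dP$ and $d\tau+s\,dH$ vanish on
$\partial_\theta$. Thus $dP\wedge(d\tau+s\,dH)=0$, which is \eqref{eq:helix}.
\end{proof}

\begin{proposition}\label{prop:carnot rank}
If $G$ is non-abelian with $m$ generators, then there is a smooth map $F\colon G\to\R^m$ such that $F-\pi$ and $d_HF$ are
bounded and $\rank d_HF\le m-1$ everywhere.
\end{proposition}

\begin{proof}
Composing the bracket with a nonzero linear functional on the second layer, we get a nonzero skew-symmetric form $\omega$ on
$V_1$. The corresponding exponential coordinate $t_0$ satisfies $d_Ht_0=\frac12\omega(\pi,d\pi)$. After a linear change of
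coordinates, we can write $\pi=(x,y,z)$ with $z\in\R^{m-2}$ and $\omega=dx\wedge dy+\omega'$, where $\omega'$ involves only $z$. For
$j\in\Z$ and $\zeta\in\Z^{m-2}$, let
\[
s:=x-6j,\qquad\tau:=t_0+\tfrac12xy-6jy-\tfrac12\omega'(\zeta,z).
\]
Then $d_H\tau=s\,dy+\frac12\omega'(z-\zeta,dz)$.

Let $\sigma\colon\R\to\R$ be smooth, with $\sigma(t)-t$ being $1$-periodic and $\sigma'=0$ outside $\Z+(-\frac18,\frac18)$. Let $\chi$ be smooth and
supported in $(-\frac13,\frac13)^{m-2}$, with $\chi=1$ in $[-\frac14,\frac14]^{m-2}$. If $m=2$, let $\chi=1$. In the region where
$|s|\le3$ and $|z-\zeta|_\infty\le\frac12$, define
\begin{align*}
F_1&:=x+\chi(z-\zeta)\big(6P(s,\tau)-3-s\big),\\
F_2&:=y+\chi(z-\zeta)H(s,\tau),\\
F_{2+i}&:=\sigma(z_i),\qquad i=1,\dots,m-2.
\end{align*}
These formulas agree near the common boundaries of the regions, and they give a smooth map with $F-\pi$ and $d_HF$
bounded. If $\sigma'(z_i)=0$ for some $i$, then $\det d_HF=0$. Otherwise $\chi=1$ near the point in question. Modulo the
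covectors $dz_i$ we then have
\[
d_HF_1=6(P_s\,dx+sP_\tau\,dy),\qquad d_HF_2=H_s\,dx+(1+sH_\tau)\,dy,
\]
and so $\det d_HF=0$ by \eqref{eq:helix}.
\end{proof}

For the positive result we apply a length--volume inequality of Besicovitch type in the abelian horizontal subgroups.
This is a version of the degree argument in \cite{DS,Se}.

\begin{proposition}\label{prop:positive}
Suppose that $V_1$ is spanned by $k$-dimensional abelian subspaces, let $p:=Q/k$, and let $d'$ be a deformation of $G$.
For every $\theta>0$ there is $C$ with the following property. If $u$ is $d'$-Lipschitz and $B$ is a $d$-ball, then there
is $c_B\in u(B)$ such that
\[
\mu(\{x\in B:|u(x)-c_B|>CT(B)\})\le\theta\mu(B),
\]
where
\[
T(B):=\nu(B)^{1/Q}\left(\vint{C_2B}(\Lip'u)^p\,d\nu\right)^{1/p}
\]
and $C_2$ depends only on $G$.
\end{proposition}

\begin{proof}
By \cite[Theorem 3.4 and Corollary 4.21]{KK}, $d\nu=w^Q\,d\mu$ with a Muckenhoupt weight $w^Q$. In particular, a subset of a
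ball that has small relative $\nu$-measure also has small relative $\mu$-measure. For $t>0$ let
$w_t(x):=\nu(B(x,t))^{1/Q}/t$. These functions are continuous, and $w_t\to w$ in $L^Q_{\loc}(G)$. Cutting a curve into arcs of
length between $t/2$ and $t$ and using \eqref{eq:mdm}, we see that
\begin{equation}\label{eq:wt}
\int_\gamma w_t\,ds\ge d'(x,y)/C\qquad\textrm{if $\gamma$ joins $x$ to $y$ and }d(x,y)\ge t.
\end{equation}
Let $u_t$ be the group convolution of $u$ with a smooth bump function at scale $t$. Then
\[
|d_Hu_t(x)|\le Cw_t(x)g_t(x),\qquad\textrm{where}\quad g_t(x):=\frac{\sup_{B(x,t)}|u-u(x)|}{\nu(B(x,t))^{1/Q}}.
\]
By \eqref{eq:mdm}, the functions $g_t$ are uniformly bounded and $\limsup_{t\to0}g_t\le C\Lip'u$.

Let $r$ be the radius of $B$, and let $e$ be the identity of $G$. By Chow's theorem and homogeneity, there is $N$ such
that every $a\in B(e,2r)$ is a product $\exp(v_1)\cdots\exp(v_N)$, where $|v_i|\le Cr$ and each $v_i$ lies in a
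$k$-dimensional abelian subspace of $V_1$. Choose $C_2$ so large that $|v_i|\le C_2r$ and all the points considered
below lie in $B^*:=C_2B$.

Let $w_B:=\nu(B)^{1/Q}/r$ and $\delta>0$. For $0<\kappa<1$, call $x\in B^*$ \emph{good} if
$\nu(B(x,s))^{1/Q}\ge\kappa w_Bs$ for all $0<s\le C_2r$. By the $5r$-covering lemma, the other points of $B^*$ have
$\nu$-measure at most $C\kappa^Q\nu(B)$. So we can fix $\kappa$, independently of $B$, such that they have $\mu$-measure at most
$\delta\mu(B)$. From now on, constants may depend on $\delta$.

Let $v\ne0$ be one of the vectors $v_i$, and let $W$ be its abelian subspace. Choose orthonormal coordinates
$(s,\zeta_2,\dots,\zeta_k)$ in $W$ with $v=(|v|,0)$. Let $\varrho:=\min\{s,|v|-s\}$ and
\[
\Sigma_t:=\{t\le s\le|v|-t,\ |\zeta_j|\le\varrho\textrm{ for all }j\}.
\]
This is a convex set, and it is a topological cube whose faces are given by $s=t$, $s=|v|-t$ and $\zeta_j=\pm\varrho$. Suppose that
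$x$ and $y:=x\exp v$ are good, and identify $W$ with a subset of $G$ by the isometry $z\mapsto x\exp z$.

Consider a curve in $\Sigma_t$ that starts at a point $z_0$ of the face $\zeta_j=\varrho$ and ends in the opposite face. It
reaches distance $\varrho_0:=\varrho(z_0)\ge t$ from $z_0$, and until it first does so we have $\varrho\le2\varrho_0$. Moreover, $z_0$
is within distance $\sqrt k\varrho_0$ of $x$ or $y$. By \eqref{eq:wt}, \eqref{eq:mdm} and the doubling property, the integral of
$w_t/\varrho$ over the curve is therefore at least $w_B/C$. Truncating the weighted distance in $\Sigma_t$ from one of these faces,
we get a Lipschitz function $h_j$ on $\Sigma_t$ that equals $0$ and $1$ on the two faces and satisfies
$|\nabla h_j|\le Cw_t/(w_B\varrho)$.

On the faces $s=t$ and $s=|v|-t$, the function $u_t$ equals $u(x)+o(1)$ and $u(y)+o(1)$ as $t\to0$, uniformly in $x$. By
the Poincar\'e--Miranda theorem, the image of $(u_t,h_2,\dots,h_k)$ contains a box of volume $|u(x)-u(y)|-o(1)$. Thus by the
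area formula,
\[
|u(x\exp v)-u(x)|\le o(1)+Cw_B^{1-k}\int_{\Sigma_t}(g_tw_t^k)(x\exp z)\,\varrho(z)^{1-k}\,dz.
\]
Note that $\int_{\Sigma_t}\varrho^{1-k}\,dz\le2^{k-1}|v|$. We integrate over the set $Y$ of all $x$ as above whose copy of
$\Sigma_t$ lies in $B^*$ for every $t$, use the right invariance of $\mu$, and let $t\to0$. By Fatou's lemma, and by H\"older's
inequality with $kp=Q$,
\begin{equation}\label{eq:sheet}
\int_Y|u(x\exp v)-u(x)|\,d\mu(x)\le Crw_B^{1-k}\int_{B^*}w^k\Lip'u\,d\mu\le CT(B)\mu(B).
\end{equation}

Now fix $a=\exp(v_1)\cdots\exp(v_N)\in B(e,2r)$. By right invariance, all the points $x\exp(v_1)\cdots\exp(v_i)$,
$0\le i\le N$, are good when $x\in B$ lies outside a set of measure $(N+1)\delta\mu(B)$. By \eqref{eq:sheet} and Chebyshev's
inequality,
\[
\mu(\{x\in B:|u(xa)-u(x)|>CT(B)\})\le(N+2)\delta\mu(B).
\]
Integrating over $a$, we find that the pairs $(x,y)\in B\times B$ with $|u(x)-u(y)|>CT(B)$ have measure at most
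$2^Q(N+2)\delta\mu(B)^2$. It remains to choose $\delta$ small and to let $c_B:=u(y)$ for a suitable $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:carnot}]
(1) With $F$ as in Proposition \ref{prop:carnot rank}, the maps $\lambda^{-1}F\circ\delta_\lambda$ are uniformly Lipschitz, have
horizontal rank at most $m-1$, and converge uniformly to $\pi$ as $\lambda\to\infty$. So $G$ has rank at most $m-1$, and Theorem
\ref{thm:rank} applies.

(2) Apply Proposition \ref{prop:positive} with $\theta=2^{-Q-2}$. If $B_1\subset B$ and $B_1$ has half the radius of $B$, then the two
exceptional sets do not cover $B_1$, and so $|c_B-c_{B_1}|\le C(T(B)+T(B_1))$. By continuity, $c_{B(x,s)}\to u(x)$ as $s\to0$.
Given $x\ne y$, we sum over the dyadic chains of balls that start from $B(x,2d(x,y))$ and shrink to $x$ and to $y$. By
\eqref{eq:reverse} and \eqref{eq:mdm},
\[
|u(x)-u(y)|\le Cd'(x,y)\Big(\mathcal M((\Lip'u)^p)(x)^{1/p}+\mathcal M((\Lip'u)^p)(y)^{1/p}\Big),
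\]
where $\mathcal M$ is the maximal operator of $(G,d',\nu)$ restricted to radii at most $Cd'(x,y)$. This implies the
$(1,p)$-Poincar\'e inequality for $p=Q/k$ \cite[Theorems 8.1.7 and 8.4.2]{HKST}.

(3) Choosing one nonzero horizontal vector in each factor gives a $k$-dimensional abelian subspace, and these subspaces span
$V_1$. So the first claim follows from (2). For the second, take the product of the maps in Proposition
\ref{prop:carnot rank}, using the identity on the factors $\R$. It has horizontal rank at most $k$, and we conclude as in (1).
\end{proof}

\begin{example}
Every non-abelian Carnot group has $Q>m$, and so it has a $1$-trivial deformation. Thus the David--Semmes theorem holds in
a Carnot group if and only if the group is abelian.

Let $p(G)$ be the infimum of the exponents $p\ge1$ for which every deformation of $G$ supports a $(1,p)$-Poincar\'e
inequality. Then $p(\He^1)=4$, and more generally $p(G)=Q$ for every non-abelian group with two generators, such as the Engel
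group. We also have $p(\He^1\times\R^j)=(4+j)/(1+j)$. The Lagrangian subspaces of the first layer of $\He^n$ are abelian of
dimension $n$, and so
\[
\frac{2n+2}{2n-1}\le p(\He^n)\le\frac{2n+2}{n}.
\]
In particular, $\He^1$ is the only Heisenberg group in which no exponent below $Q$ is stable.
\end{example}

We have not been able to close the gap for the higher Heisenberg groups.

\begin{openproblem}
Is $p(\He^n)=2+2/n$ for all $n\ge2$? By Theorem \ref{thm:rank}, it would suffice to show that $\He^n$ has rank at most $n$.
\end{openproblem}

\end{document}
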